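# Measure equivalent right-angled Artin groups are quasi-isometric after clique reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if two right-angled Artin groups are measure equivalent, then their clique reductions are quasi-isometric. No hypothesis is made on the defining graphs. Horbez and Huang proved that measure equivalent transvection-free right-angled Artin groups have isomorphic extension graphs; our theorem removes the hypothesis and strengthens the conclusion. It also determines all right-angled Artin groups measure equivalent to a given one, for two families that allow infinite outer automorphism groups.

## 1. Introduction

Let $G_\Gamma$ be the right-angled Artin group (RAAG) of a finite nonempty simple graph $\Gamma$. The graph is *clique-reduced* if distinct vertices have distinct stars. Identifying vertices with equal stars gives a clique-reduced graph $\Gamma^{\rm red}$. The group $G_\Gamma$ is a graph product of free abelian groups over $\Gamma^{\rm red}$, so it is measure equivalent (ME) to $G_{\Gamma^{\rm red}}$ [HH1, Corollary 4.3].

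The best previous results on the ME classification of RAAGs are the following.

- Horbez and Huang [HH1] proved that ME transvection-free RAAGs have isomorphic extension graphs, and that ME RAAGs with finite $\mathrm{Out}$ are isomorphic.
- Escalier and Horbez [EH] proved that the untransvectable part of the extension graph is an ME invariant of clique-reduced RAAGs. They also classified graph products of infinite groups over graphs without transvections or partial conjugations.
- Horbez and Huang [HH2] determined all RAAGs that are ME to a given RAAG with finite $\mathrm{Out}$.
- Dumas, Huang, Kunnawalkam Elayavalli and Teryoshin [DHKT] classified free products of direct products of at least two nonabelian free groups.

**Theorem A.** *Let $\Gamma,\Delta$ be any finite graphs. If $G_\Gamma$ and $G_\Delta$ are measure equivalent, then $G_{\Gamma^{\rm red}}$ and $G_{\Delta^{\rm red}}$ are quasi-isometric.*

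Thus every quasi-isometry invariant of clique-reduced RAAGs is an ME invariant. Transvection-free graphs are clique-reduced, and quasi-isometric RAAGs without non-adjacent transvections have isomorphic extension graphs [Hu, §1.3]. So Theorem A contains the main theorem of [HH1].

It is strictly stronger even for transvection-free groups. Take two pentagons glued at a vertex $v$. Form a second graph by replacing one pentagon with its double along the star of $v$. The two RAAGs are transvection-free and have proportional $\ell^2$-Betti numbers. Their extension graphs are isomorphic: each is a tree of copies of the pentagon's extension graph, with infinitely many copies glued at each conjugate of $v$. The groups are not quasi-isometric [Ma, §1], so they are not ME.

Following Huang, a connected graph has

- *type II* if $\mathrm{lk}(v)\cap\mathrm{lk}(w)$ never separates it, for $v\ne w$;
- *weak type I* if no star separates it and it is not the union of the stars of two vertices at distance 2.

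For example, every 2-connected graph of girth at least 5 has type II.

**Corollary B.** *Suppose $\Gamma^{\rm red}$ has type II or weak type I, and let $\Delta$ be arbitrary. Then $G_\Gamma$ and $G_\Delta$ are ME if and only if $G_{\Gamma^{\rm red}}$ and $G_{\Delta^{\rm red}}$ are commensurable, and this is decidable. If both reduced graphs have weak type I, the condition is that they are isomorphic.*

*Proof.* A RAAG quasi-isometric to one of type II or weak type I is commensurable to it, and this is decidable. Quasi-isometric RAAGs of weak type I are isomorphic. These statements are [Hu, Theorems 1.2, 1.3, 1.6 and Corollary 1.7]. Combine them with Theorem A and the fact that commensurable groups are ME. ∎

Clique reduction is necessary in Theorem A, since $\mathbb Z$ and $\mathbb Z^2$ are ME. The converse of Theorem A fails for the groups $(F_3\times F_3)*F_n$ [HH1], and we do not obtain a complete ME classification of all RAAGs.

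**Method and credit.** Section 2 defines a modified extension graph $\hat E$. Section 3 turns a coupling into an equivariant family of isomorphisms of these graphs, following Kida's general strategy [Ki]. It uses intertwining in couplings [Sa, DD] and the parabolic supports of [HH1]. Lemma 3.3 is a measured form of the relative amenability of commutants familiar from von Neumann algebras (compare [HI]). Section 4 shows that these isomorphisms preserve certain densities, related to Huang's indistinguishable branches [Hu] and Margolis's stretch factors [Ma]. Section 5 straightens a density-preserving isomorphism into a quasi-isometry. Its local step adapts ideas from [Wh, PW, BN].

## 2. Cuts and the graph $\hat E$

From now on all defining graphs are clique-reduced.

### 2.1. Notation

Let $G=G_\Gamma$. The vertices of the extension graph $E$ [KK] are the conjugates of the standard generators, and distinct vertices are adjacent if they commute. The group $G$ acts by conjugation. The translates $g\Gamma\subset E$ are called *chambers*.

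In any graph, we identify vertex sets with induced subgraphs. We write $S^\perp$ for the set of vertices adjacent to all of $S$, and $\partial S$ for the set of vertices outside $S$ with a neighbour in $S$.

For $A\subset\Gamma$, the subgroup $G_A=\langle A\rangle$ is *standard*, and its conjugates are *parabolic of type $A$*. **We identify a parabolic subgroup with the set of vertices of $E$ that it contains.** We use the following standard facts (see [HH1, §1] and [KK]).

- The vertices of $G_A$ are the $G_A$-conjugates of elements of $A$, and $A^\perp=G_A^\perp=G_{\Gamma\cap A^\perp}$.
- The normaliser of a parabolic subgroup $P$ is $N(P)=P\times P^\perp$.
- Intersections of parabolic subgroups are parabolic. If $P\subsetneq P_1$ are parabolic, then $P$ is parabolic in $P_1$, of strictly smaller type and infinite index.
- Consequently, parabolic subgroups $P_1,\dots,P_k$ with $P_i\subset P_j^\perp$ for $i\neq j$ are simultaneously conjugate to standard ones.

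Label the edge $(g,ga)$ of the Cayley graph by $gag^{-1}$. This vertex lies in both $g\Gamma$ and $ga\Gamma$. Let $\pi_v(g)$ be the signed number of edges labelled $v$ on a path from $1$ to $g$. It is well defined because opposite sides of a relator square have the same label. A geodesic never crosses two edges with the same label in opposite directions, so
$$d(g,h)=\sum_{v\in E}|\pi_v(g)-\pi_v(h)|.$$

The elements $g$ for which $g^{-1}Pg$ is standard form a coset, connected by edges with labels in $P\cup P^\perp$. So for $v\notin P\cup P^\perp$, the function $\pi_v$ has a constant value $\pi_v(P)$ on them. Since adjacent vertices share a chamber, we get:

**(2.1)** If $C\subset E\setminus\mathrm{st}(v)$ is connected, then $\pi_v(g)$ is the same for all chambers $g\Gamma$ meeting $C$.

### 2.2. Cuts and wings

Let $\Lambda$ be a set of vertices in a graph $X$. A *wing* at $\Lambda$ is a component $D$ of $X\setminus\Lambda$ with $\partial D=\Lambda$. A component meeting $\Lambda^\perp$ is a wing. Such wings are *thick*, and the others are *thin*.

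We call $\Lambda$ a *cut* if either $\Lambda=\emptyset$, or $\Lambda^\perp\ne\emptyset$ and $\Lambda$ has at least two wings. A cut is *free* if it has at least two thick wings. In that case $(\Lambda^\perp)^\perp=\Lambda$. The definitions give:

**(2.2)** If $v\in\Lambda^\perp$, every wing at $\Lambda$ not containing $v$ is a component of $X\setminus\mathrm{lk}(v)$.

**Lemma 2.1.** *Let $\Lambda$ be a cut of $E$.*

*(a) If $g\Gamma$ meets two wings at $\Lambda$, then $g^{-1}\Lambda$ is standard.*

*(b) The set $\Lambda$ is parabolic, and as a group it preserves each of its wings. Two given vertices lie in different wings for only finitely many cuts.*

*(c) Suppose $\Lambda=G_A$ and $\Lambda^\perp=G_B$. Let $D_1,\dots,D_m$ be the wings meeting $\Gamma$, and put $B_i=B\cap D_i$. Then $G_B$ is the free product of the $G_{B_i}$. The map $qG_{B_i}\mapsto qD_i$ is a bijection from $\bigsqcup_i G_B/G_{B_i}$ to the set of wings, and $D_i\cap\Lambda^\perp=G_{B_i}$.*

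*Proof.* We may assume there are at least two wings. Fix $v\in\Lambda^\perp$. Each $x\in\Lambda$ fixes $v$ and a vertex of every wing. By (2.2), it preserves some wing. Hence it preserves $\Lambda$, and therefore every wing.

(a) Take $g=1$ and $A=\Lambda\cap\Gamma$. By the previous paragraph, $G_A\subset\Lambda$. Let $u,w\in\Gamma$ lie in distinct wings $D,D_*$. They lie in different components of $\Gamma\setminus A$. So $G$ is an amalgam over $G_A$ with $u$ and $w$ in different factors.

Let $e$ be the base edge of the Bass–Serre tree. Every vertex of $E\setminus G_A$ is elliptic, and its fixed set lies on one side of $e$. Commuting elliptic elements have a common fixed point, so adjacent vertices determine the same side. Thus $G_A$ separates $u$ from $w$ in $E$. If there were $x\in\Lambda\setminus G_A$, the connected set $D\cup\{x\}\cup D_*$ would contradict this.

(b) Let $u\in D$ and $w\in D_*$ lie in distinct wings. Choose a geodesic $g_0,\dots,g_n$ with $u\in g_0\Gamma$ and $w\in g_n\Gamma$, depending only on $u,w$. Let $g_i\Gamma$ be the last of these chambers meeting $D$. We claim that it meets two wings, which proves (b) by (a).

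This is clear if $i=n$. Otherwise let $x$ label $(g_i,g_{i+1})$, so that $g_{i+1}=x^{\pm1}g_i$. Then $x\notin D\cup\Lambda$. Suppose the component $C$ of $x$ in $E\setminus\Lambda$ is not a wing. Then $D\cup D_*\cup(\Lambda\setminus\partial C)$ is connected and avoids $\mathrm{st}(x)$. By (2.1), $\pi_x(g_0)=\pi_x(g_n)$. This is impossible for a geodesic crossing an edge labelled $x$.

(c) By the claim, each wing meets a chamber $g\Gamma$ with $g^{-1}\Lambda$ standard, that is, with $g\in G_A\times G_B$. So each wing is some $qD_i$ with $q\in G_B$. There are no edges between distinct $B_i$, and $G_{B_i}$ preserves $D_i$.

Suppose $qD_i=D_j$. By (2.1), $\pi_v(q)=0$ for all $v\in\Lambda^\perp\setminus D_j$. A geodesic from $1$ to $q$ therefore has all its labels in $D_j$, and by induction on length it stays in $G_{B_j}$. So $q\in G_{B_j}$ and $i=j$. Applying this to the vertices $q\cdot b$ with $b\in B_i$ gives the last assertion. ∎

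### 2.3. The graph $\hat E$

For $v,w\in E$, write $v\le w$ if $\mathrm{lk}(v)\subset\mathrm{st}(w)$. Call $v$ *loose* if $v\le w$ for some $w\notin\mathrm{st}(v)$, and *stable* otherwise. Thus $v$ is loose exactly when $\mathrm{lk}(v)$ is a free cut. Cuts are upward closed for $\le$, because a vertex whose star meets two wings belongs to the cut.

If $v\le w$ are adjacent, then $\mathrm{st}(v)\subset\mathrm{st}(w)$ and $w$ is stable. Indeed, $w\le x$ gives $v\in\mathrm{st}(x)$, so $x\in\mathrm{st}(v)\subset\mathrm{st}(w)$.

Call a clique *closed* if it is upward closed. Its vertices are then stable. For stable $v$, the set ${\uparrow}v=\{w:v\le w\}$ is a closed clique. So is ${\uparrow}v\setminus\{v\}$, because $\Gamma$ is clique-reduced. Distinct stable vertices $u,v$ are adjacent exactly when they lie in a common closed clique, for instance ${\uparrow}u\cup{\uparrow}v$.

The vertices of $\hat E$ are the stable vertices of $E$, together with two *markers* $(\Lambda,1),(\Lambda,2)$ for each free cut $\Lambda$. The *support* $|b|$ is $\{b\}$ if $b$ is stable, and $\Lambda^\perp$ if $b$ is a marker of $\Lambda$. Join $b$ and $c$ when $|b|\subset|c|^\perp$.

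For $v\in E$, put $\hat v=v$ if $v$ is stable, and $\hat v=(\mathrm{lk}(v),1)$ if $v$ is loose. Then:

**(2.3)** $b$ is adjacent to $\hat v$ if and only if $v\in|b|^\perp$. If $v\in|b|$, then $\mathrm{lk}(b)\subset\mathrm{lk}(\hat v)$.

Let $\hat\Gamma$ be the finite set of vertices with standard support. The $G$-orbit of $b$ meets $\hat\Gamma$ in exactly one vertex $\bar b$. Every clique lies in some $g\hat\Gamma$, so $b\mapsto\bar b$ preserves adjacency. For $\Lambda\subset E$, put $\hat\Lambda=\{b:|b|\subset\Lambda\}$. A marker of $\Lambda$ has link $\hat\Lambda$.

**Lemma 2.2.** *The map $\Lambda\mapsto\hat\Lambda$ is a bijection from cuts of $E$ to cuts of $\hat E$. The wings at $\hat\Lambda$ are:*

- *the two markers of $\Lambda$, as singletons, if $\Lambda$ is free;*
- *one "ordinary" wing $\hat D\supset\{\hat v:v\in D\}$ for each wing $D$ at $\Lambda$ that is not a single loose vertex.*

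*Moreover, $\hat D\cap\hat\Lambda^\perp=\{b:|b|\subset D\cap\Lambda^\perp\}$. Lemma 2.1(a) and the finiteness in Lemma 2.1(b) hold for $\hat E$ and $\hat\Gamma$.*

*Proof.* Call $\Lambda\subset E$ saturated if $v\in\Lambda$ implies $\hat v\in\hat\Lambda$. Cuts are saturated, being upward closed.

Let $\Lambda$ be saturated. Paths in $E\setminus\Lambda$ map to paths in $\hat E\setminus\hat\Lambda$. Conversely, a path $(b_i)$ lifts by choosing any $v_i\in|b_i|\setminus\Lambda$. So the components containing an edge correspond bijectively, $D\leftrightarrow\hat D$.

If $\hat D$ is a wing, so is $D$, by (2.3). Conversely, let $D$ be a wing and $b\in\hat\Lambda$. We must show that $D$ meets $|b|^\perp$. This is clear for stable $b$. For a marker it holds because $D$ is connected and has neighbours in two wings at $|b|^\perp$.

A singleton $\{b\}$ is a wing at $\hat\Lambda$ exactly when $|b|^\perp=\Lambda$. This proves the description of the wings. It also shows that a saturated $\Lambda$ is a cut if and only if $\hat\Lambda$ is.

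Now let $\Sigma$ be a nonempty cut of $\hat E$, and put $\Lambda=\{v:\hat v\in\Sigma\}$. A vertex with neighbours in two wings belongs to $\Sigma$. So (2.3) gives $\Sigma\subset\hat\Lambda$, and $\Lambda$ is saturated. Let $b\in\hat\Lambda$ be a marker. Each wing at $\Sigma$ is adjacent to all $\hat v$ with $v\in|b|$. Either one of these $\hat v$ has the same link as $b$, or they meet two wings at $\mathrm{lk}(b)$. In both cases each wing at $\Sigma$ meets $\mathrm{lk}(b)$, so $b\in\Sigma$. Hence $\Sigma=\hat\Lambda$.

For $b\in\hat D$ we have $|b|\setminus\Lambda\subset D$, which gives the formula for $\hat D\cap\hat\Lambda^\perp$. If also $b\in g\hat\Gamma$, then the generating set $|b|\cap g\Gamma$ of $|b|$ is not contained in $\Lambda$, so it meets $D$. This reduces the last assertions to Lemma 2.1, the case of a marker of $\Lambda$ being immediate. ∎

### 2.4. Balanced colourings

When working in $\hat E$ we drop the hats on cuts and wings. We write $P_\Lambda$ for the parabolic subgroup $\Lambda^\perp$ computed in $E$. It fixes $\Lambda$ pointwise and acts freely on the thin wings at $\Lambda$.

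A thin wing $D$ at $\Lambda$ is *flat* if $Q(D):=\Lambda^\perp$ is a clique of $\hat E$. Equivalently, $P_\Lambda$ is abelian. Then $Q(D)$ consists of stable vertices and is a basis of $P_\Lambda$.

Let $G'=G_{\Gamma'}$ be a second group, with graph $\hat E'$. Isomorphisms between these graphs are always required to send markers to markers and stable vertices to stable vertices. A *colouring* assigns a colour to every wing at every cut of $\hat E$ and $\hat E'$, invariantly under $G$ and $G'$.

Two wings at $\Lambda$ are in the same *class* if some colour-preserving automorphism fixes $\Lambda$ pointwise and sends one to the other. Classes are $P_\Lambda$-invariant, and colour-preserving isomorphisms send classes to classes. Let $n(D)$ be the number of $P_\Lambda$-orbits in the class of $D$. It is finite by Lemma 2.1.

The colouring is *balanced* if there is a positive function $s$ on the stable vertices of both graphs, constant on orbits, such that for flat wings the number
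$$n(D)\Big/\prod_{v\in Q(D)}s(v)$$
depends only on the colour of $D$.

Theorem A follows from the next two theorems.

**Theorem C.** *If $G$ and $G'$ are ME, there are a balanced colouring and a colour-preserving isomorphism $\hat E\to\hat E'$.*

**Theorem D.** *If there are a balanced colouring and a colour-preserving isomorphism $\hat E\to\hat E'$, then $G$ and $G'$ are quasi-isometric.*

## 3. From a coupling to isomorphisms

Let $(\Omega,\mu)$ be an ME coupling: $G$ and $G'$ act by commuting, free, measure-preserving actions with fundamental domains of finite positive measure. Sets are measurable, and statements hold almost everywhere. We write $\mu(Z/H)$ for the measure of a fundamental domain of $H$ in $Z$. All definitions and results are symmetric in $G$ and $G'$.

### 3.1. Matched subgroups

For $H\le G$ and $M\le G'$, a *witness* is an $(H\times M)$-invariant set $Z$ with $\mu(Z/M)<\infty$. Write $H\prec M$ at $\omega$ if $\omega$ lies in the essential union of the witnesses. This relation persists when $H$ is shrunk or $M$ is enlarged.

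**Lemma 3.1.** *(a) If $H\prec M_1$ and $H\prec M_2$, then $H\prec M_1\cap M_2$.*

*(b) If $H_2$ normalises $H_1$ and $H_1,H_2\prec M$, then $H_1H_2\prec M$.*

*(c) If $H\prec M\prec K$ with $H,K\le G$, then $[H:H\cap K]<\infty$.*

*Proof.* A witness meets almost every $G'$-orbit in finitely many $M$-orbits, and this number is $H$-invariant. So it suffices to use witnesses for which the number is bounded. Intersecting two such witnesses proves (a).

(b) The orthogonal projection $e$ of $L^2(\Omega/M)$ onto the $H_1$-invariant vectors commutes with $H_2$. On $\{H_1\prec M\}$ it is a conditional expectation. If $Z$ is a witness for $H_2$, then $e1_Z$ is $H_1H_2$-invariant and positive on $Z\cap\{H_1\prec M\}$. Its superlevel sets are the required witnesses.

(c) Take bounded witnesses $Z,Z'$ for the two relations, with $\mu(Z\cap Z')>0$. The sets $h(Z\cap Z')/M$, for $h\in H/(H\cap K)$, have equal positive measure and overlap with bounded multiplicity. They lie in $Z/M$, which has finite measure. ∎

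By (a), there is a smallest parabolic subgroup $\Theta_\omega(H)\le G'$ with $H\prec\Theta_\omega(H)$. Define $\Theta'_\omega$ symmetrically. These maps preserve inclusions and are equivariant.

The set $Z=\{\Theta H=M\}$ is invariant under $N(H)\times N(M)$, and $Z/N(M)$ embeds in $\Omega/G'$. Hence $\Theta N(H)\subset N(\Theta H)$. By (c), $P\subset\Theta'\Theta P$ for every parabolic $P$.

Call a parabolic subgroup $P$ *matched* at $\omega$ if $\Theta'\Theta P=P$. The two inclusions above and Lemma 3.1(b), applied in both directions, give:

**(3.1)** $\Theta$ is an order isomorphism between the matched subgroups of $G$ and of $G'$. Matched subgroups are closed under intersections, normalisers, and products $P_1P_2$ with $P_2\subset N(P_1)$. The map $\Theta$ respects these operations.

Intersecting witnesses for the two directions gives:

**(3.2)** The set where $P$ is matched and $\Theta P=M$ is a countable union of ME couplings of $P$ and $M$. If it is not null, then $P$ is abelian if and only if $M$ is, since amenability is an ME invariant.

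### 3.2. Centralisers

**Lemma 3.3.** *Let $H,C\le G$ commute, and let $Z=\{\Theta H=M\}$. Let $N(M)$ act on $M=N(M)/M^\perp$ by translation. There are $N(M)$-equivariant maps $\xi_n:Z\to\mathrm{Prob}(M)$ such that*
$$\int_{Z/N(M)}\|\xi_n(c\omega)-\xi_n(\omega)\|_1\,d\mu\longrightarrow0\qquad\text{for all }c\in C.$$

*Proof.* Assume $M=G'_S\neq1$ and $\mu(Z)>0$. For $w\in S$, let $T_w$ be the Bass–Serre tree of $M$ as an HNN extension of $G'_{S\setminus\{w\}}$ over $G'_{S\cap\mathrm{lk}(w)}$. Using a fundamental domain, choose an $N(M)$-equivariant map $o_w$ from $Z$ to the vertices of $T_w$. We claim that
$$\inf_{h\in H}\ \sum_{w\in S}\int_{Z/N(M)}e^{-d(o_w(\omega),o_w(h\omega))}\,d\mu=0.$$

The kernel $e^{-d}$ on a tree is positive definite. So there is a unitary representation $\mathcal H_w$ of $M$ spanned by unit vectors $\delta_y$, indexed by the vertices of $T_w$, with $\langle\delta_y,\delta_z\rangle=e^{-d(y,z)}$. The group $H$ acts unitarily on the equivariant maps $Z\to\bigoplus_w\mathcal H_w$ that are square integrable over $Z/N(M)$.

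If the claim fails, the vector of least norm in the closed convex hull of the $H$-orbit of $(\delta_{o_w})_w$ is a nonzero invariant vector $(\zeta_w)_w$. Fix $w$ with $\zeta_w\ne0$. Where $\zeta_w(\omega)\ne0$, the function $y\mapsto|\langle\zeta_w(\omega),\delta_y\rangle|$ is nonzero and tends to $0$ as $y$ leaves bounded sets. Take the centre of the bounded set where it exceeds half its supremum. If this centre is the midpoint of an edge, take the origin of that edge for the HNN orientation.

This defines an $H$-invariant, $N(M)$-equivariant map from a set of positive measure to the vertices of $T_w$. The preimage of the base vertex is a non-null witness for $H\prec G'_{S\setminus\{w\}}\times M^\perp$. This contradicts $\Theta H=M$ and proves the claim.

Choose $h_n\in H$ with $d(o_w(\omega),o_w(h_n\omega))\to\infty$ in measure for all $w$. Let $\xi_{n,w}(\omega)$ be uniform on the edges of the segment $[o_w(\omega),o_w(h_n\omega)]$. Make any equivariant choice when the segment is a point.

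Fix $c\in C$ and put $\ell(\omega)=d(o_w(\omega),o_w(c\omega))$. The endpoints of the segments for $\omega$ and $c\omega$ are at distances $\ell(\omega)$ and $\ell(h_n\omega)$. The distributions of these distances do not depend on $n$. Hence $\|\xi_{n,w}(c\omega)-\xi_{n,w}(\omega)\|_1\to0$ in measure.

Finally, $M$ acts freely on the product of the edge sets of the $T_w$, because a stabiliser is parabolic of type contained in $S\cap\bigcap_{w\in S}\mathrm{lk}(w)=\emptyset$. Push $\bigotimes_w\xi_{n,w}$ forward by an equivariant map from this product to $M$. ∎

**Proposition 3.4.** *If $P$ is parabolic with trivial centre, then $P^\perp$ is matched almost everywhere.*

*Proof.* Assume $P=G_A$. Suppose that $\{\Theta P^\perp=R\}$ and $Z'=\{\Theta'R=U\}$ meet in positive measure, so that $P^\perp\subset U$. The set $Z=\{\Theta P^\perp=R\}\cap GZ'$ is invariant under $P\times N(R)$. Normalise $\mu(Z/N(R))=1$.

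Apply Lemma 3.3 to $(H,C)=(P^\perp,P)$. On $R^\perp$-invariant functions $\phi\in L^\infty(Z)$, define the means
$$m_n(\phi)=\int_{Z/N(R)}\sum_{y\in R}\xi_n(\omega)(y)\,\phi(y^{-1}\omega)\,d\mu.$$
Any weak-* cluster point $m$ is $P$-invariant.

Now apply Lemma 3.3 in the other direction, to $(R,R^\perp)$. Extending equivariantly from $Z'$ to $GZ'$ gives $G$-equivariant maps $\xi'_n:GZ'\to\mathrm{Prob}(G/U^\perp)$. They are asymptotically $R^\perp$-invariant, locally in measure.

For $\psi\in\ell^\infty(G/U^\perp)$, let $J\psi\in L^\infty(Z)$ be the weak-* limit of $\omega\mapsto\int\psi\,d\xi'_n(\omega)$ along a fixed nonprincipal ultrafilter. The map $J$ is positive, unital and $P$-equivariant, and its values are $R^\perp$-invariant. So $m\circ J$ is a $P$-invariant mean on $G/U^\perp$.

Suppose some $a\in A$ is not in the type of $U^\perp$. Since $P$ has trivial centre, there is $b\in A\setminus\mathrm{st}(a)$. The free group $\langle a,b\rangle$ acts on $G/U^\perp$ with parabolic stabilisers of type contained in $\{b\}$. These are amenable, which is incompatible with an invariant mean.

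Hence $A$ lies in the type of $U^\perp$. Equivalently, the type of $U$ lies in that of $P^\perp$. Therefore $U=P^\perp$. ∎

In particular, every free cut $\Lambda$ of $E$ is matched, because $\Lambda=(\Lambda^\perp)^\perp$ and $\Lambda^\perp$ is a nontrivial free product.

### 3.3. Recognising $\hat E$

**Lemma 3.5.** *Closed cliques are matched, and $\Theta$ sends them to closed cliques.*

*Proof.* We induct on size. By (3.1), it suffices to treat ${\uparrow}v$ for stable $v\in\Gamma$. Put $\tau={\uparrow}v\setminus\{v\}$. This is the set of vertices of $\mathrm{lk}_\Gamma(v)$ adjacent to all its other vertices. So $A=\mathrm{lk}_\Gamma(v)\setminus\tau$ generates a group with trivial centre. Stability of $v$ gives
$$G_{{\uparrow}v}=G_A^\perp\cap N(G_\tau),$$
which is matched by Proposition 3.4 and (3.1).

Let $\kappa$ be a closed clique, and suppose $\Theta\kappa=M$ on a set of positive measure. By equivariance, assume $M=G'_S$. By (3.2), $S$ is a clique. If it is not closed, there are $w\in S$ and $x\in\Gamma'\setminus S$ with $w\le x$. Let $\alpha$ be the transvection $w\mapsto wx$.

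The first paragraph also applies to the generating set $\alpha(\Gamma')$ of $G'$. So, on a smaller set of positive measure, $\langle\kappa\rangle\prec\alpha(M_1)\prec\langle\kappa\rangle$ for some parabolic $M_1$. By Lemma 3.1(a) and (c), $M\cap\alpha(M_1)$ has finite index in both groups.

Thus $\alpha^{-1}(M)$ and $M_1$ span the same subspace of $H_1(G';\mathbb Q)$. The second spans a coordinate subspace. The first does not, since its span contains $w-x$ but not $w$. This is a contradiction. ∎

**Lemma 3.6.** *$\Theta$ sends free cuts of $E$ to free cuts of $E'$.*

*Proof.* Let $\Lambda$ be matched. Call $M\not\subset\Lambda$ a *test subgroup* if it is a closed clique, or if $M=N(M_1)$ with $M_1$ matched, $M_1\not\subset\Lambda$ and $M_1^\perp\not\subset\Lambda$. Note that
$$M_1^\perp\subset\Lambda\iff N(M_1)=M_1\,(N(M_1)\cap\Lambda).\tag{3.3}$$
By (3.1) and Lemma 3.5, $\Theta$ therefore maps the test subgroups for $\Lambda$ bijectively to those for $\Theta\Lambda$.

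For a test subgroup $M$, the set $M\setminus\Lambda$ is connected, being a clique or a nontrivial join. Every stable vertex outside $\Lambda$ lies in a test subgroup. So does every edge $\{u,w\}$ of $E\setminus\Lambda$: use ${\uparrow}u\cup{\uparrow}w$ if both ends are stable, and $N(\mathrm{lk}(u))$ if $u$ is loose.

Consider the equivalence relation on test subgroups generated by $M\cap M_*\not\subset\Lambda$. Its classes correspond to the components of $E\setminus\Lambda$ other than single loose vertices. Such a component meets $\Lambda^\perp$ exactly when its class contains some $M$ with $M\cap N(\Lambda)\not\subset\Lambda$. Hence $\Theta$ preserves the number $t(\Lambda)$ of thick wings that are not single loose vertices. It also preserves the condition $\Lambda^\perp\neq\emptyset$, which says $N(\Lambda)\ne\Lambda$.

If $\Lambda$ is a free cut, then $t(\Lambda)\in\{0,\infty\}$ by Lemma 2.1(c). If $\Lambda^\perp\ne\emptyset$ and $\Lambda$ is not a free cut, then $t(\Lambda)=1$. The lemma follows. ∎

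The cliques ${\uparrow}v$ are exactly the join-irreducible elements of the poset of closed cliques. So we can define $\theta_\omega:\hat E\to\hat E'$ by
$${\uparrow}\theta_\omega(v)=\Theta_\omega({\uparrow}v),\qquad \theta_\omega(\Lambda,i)=(\Theta_\omega\Lambda,i).$$
This is a bijection. It is an isomorphism because of the following descriptions of adjacency.

- Distinct stable vertices are adjacent when they lie in a common closed clique.
- A stable $v$ is adjacent to a marker of $\Lambda$ when ${\uparrow}v\subset\Lambda$.
- Markers of $\Lambda_1$ and $\Lambda_2$ are adjacent when $\Lambda_1^\perp\subset\Lambda_2$, which is preserved by (3.3).

The family is measurable, and $\theta_{(g,g')\omega}=g'\theta_\omega g^{-1}$.

## 4. Proof of Theorem C

Relate wings $D\subset\hat E$ and $D'\subset\hat E'$ if $\theta_\omega D=D'$ on a set of positive measure. Take as colours the classes of the equivalence relation this generates. By equivariance this is a colouring. There are countably many wings, so almost every $\theta_\omega$ preserves colours. It remains to prove that the colouring is balanced.

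**Lemma 4.1.** *There are measurable functions $r_v:\Omega\to(0,\infty)$, for stable $v$, such that every flat wing $D\subset\hat E$ satisfies*
$$\frac{n(D)}{n(\theta_\omega D)}=\prod_{v\in Q(D)}r_v(\omega).$$

*Proof. Step 1: indices.* Let $\tau$ be a closed clique. Partition $\Omega$ according to $\theta_\omega|_\tau$, and on each part write $\tau'=\theta_\omega\tau$. On the $\langle\tau,\tau'\rangle$-invariant subsets $W$ of a part, the measures $\mu(W/\langle\tau\rangle)$ and $\mu(W/\langle\tau'\rangle)$ are equivalent. They are $\sigma$-finite by (3.2). Let $I_\tau$ be the derivative of the first with respect to the second. By uniqueness, it is invariant under the centraliser of $\tau\cup\tau'$ in $G\times G'$. Put
$$r_v=I_{{\uparrow}v}\big/I_{{\uparrow}v\setminus\{v\}}.$$

Fix a closed clique $\kappa$ and one part $Z$ of the partition for $\kappa$. Write $v'=\theta_\omega v$ for $v\in\kappa$. If $S\subset\kappa\cup\kappa'$ and $\langle S\rangle$ acts freely on $Z$ with a measurable fundamental domain, let $\mu_S(W)=\mu(W/\langle S\rangle)$ on $\langle\kappa,\kappa'\rangle$-invariant sets $W\subset Z$.

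Let $\tau\subset\kappa$ be closed, and suppose $\langle S\rangle$ has a $\langle\tau,\tau'\rangle$-invariant fundamental domain $F$. Applying the definition of $I_\tau$ to $W\cap F$ gives
$$\mu_{S\cup\tau}=I_\tau\,\mu_{S\cup\tau'}.\tag{4.1}$$

Such an $F$ exists when $S\subset\kappa\setminus\tau$. Indeed, choose a $\langle\tau\rangle$-invariant, $\langle S\rangle$-equivariant map $Z\to\mathbb Z^S$. On $Z/\langle\tau\rangle$, replace each coordinate by its lower conditional median given the $\langle\tau'\rangle$-invariant sets. This is legitimate by $\sigma$-finiteness. The new map is still equivariant, and its zero set is a suitable $F$. The same holds when $S\subset\kappa'\setminus\tau'$.

*Step 2: multiplicativity.* Let $v$ be minimal in $\kappa$. Put $\kappa_0=\kappa\setminus\{v\}$, $\tau={\uparrow}v\setminus\{v\}$ and $S=\kappa_0\setminus\tau$. Three applications of (4.1) give
$$\mu_\kappa=I_{{\uparrow}v}\,\mu_{S\cup\tau'\cup\{v'\}},\qquad
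\mu_{\kappa_0\cup\{v'\}}=I_\tau\,\mu_{S\cup\tau'\cup\{v'\}},\qquad
\mu_{\kappa_0\cup\{v'\}}=I_{\kappa_0}\,\mu_{\kappa'}.$$
For the middle one, take $F$ to be the intersection of a $\langle{\uparrow}v,{\uparrow}v'\rangle$-invariant domain for $\langle S\rangle$ and a $\langle\kappa_0,\kappa_0'\rangle$-invariant domain for $\langle v'\rangle$. Hence $I_\kappa=r_vI_{\kappa_0}$, and by induction $I_\kappa=\prod_{v\in\kappa}r_v$.

*Step 3: counting wings.* Let $D$ be a flat wing at $\Lambda$. Put $Q=Q(D)$, $\kappa=\bigcup_{v\in Q}{\uparrow}v$ and $\tau=\kappa\cap\Lambda$. The star of every vertex of $\kappa$ contains $\Lambda$, so $\kappa=Q\sqcup\tau$. The clique $\tau$ is closed, and $\langle\tau\rangle$ preserves each wing at $\Lambda$.

Let $\mathfrak c$ be the class of $D$. Let $W\subset Z$ be an invariant set on which $\theta_\omega\mathfrak c$ is a fixed class $\mathfrak c'$. Let $n,n'$ be the numbers of orbits in these classes. The group $\langle\tau,Q,Q'\rangle$ acts on
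$$\{(\omega,C,\theta_\omega C):\omega\in W,\ C\in\mathfrak c\}\ \cong\ W\times\mathfrak c\ \cong\ W\times\mathfrak c'.$$
Computing the covolume in the two descriptions gives $n\,\mu_{\tau\cup Q'}(W)=n'\mu_\kappa(W)$. By (4.1), $nI_\tau=n'I_\kappa$. Step 2 finishes the proof. ∎

We now replace the random factors $r_v$ by fixed weights. Let $\mathcal W$ be the finite set of orbits of flat wings in the two graphs. Represent each orbit by a wing $D$ at a standard cut, so that $Q(D)$ lies in $\Gamma$ or $\Gamma'$. Let $V\subset\mathbb R^{\mathcal W}$ be the space of functions
$$D\mapsto\sum_{v\in Q(D)}x(v),\qquad x\in\mathbb R^{\Gamma\sqcup\Gamma'}.$$

Define a Markov operator $T$ on $\mathbb R^{\mathcal W}$. For $D\subset\hat E$, let $T\phi(D)$ be the average of $\phi(\theta_\omega D)$ over $\Omega/G'$. For $D\subset\hat E'$, use $\theta_\omega^{-1}$ and $\Omega/G$.

Since $\theta_\omega$ maps $Q(D)$ bijectively to $Q(\theta_\omega D)$, we have $TV\subset V$. Put $a=\log n$. For almost every $\omega$, Lemma 4.1 shows that $D\mapsto a(D)-a(\theta_\omega D)$ has the form defining $V$ on the representatives in $\hat E$. This vector takes only finitely many values as $\omega$ varies. Averaging, and doing the same in $\hat E'$, gives $a-Ta\in V$.

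Let $\beta$ be the limit of the Cesàro averages of $T^ka$. Then $a-\beta\in V$ and $T\beta=\beta$. Positivity of the transitions of $T$ is a symmetric relation, and its communicating classes are the colours. By the maximum principle, $\beta$ is constant on each colour. Write $(a-\beta)(D)=\sum_{v\in Q(D)}\log s(v)$ and extend $s$ along orbits. This $s$ balances the colouring. ∎

## 5. Proof of Theorem D

Fix a balanced colouring with weights $s$. All constants may depend on $\Gamma,\Gamma'$ and $s$. Cuts are now taken in $\hat E$ or $\hat E'$.

### 5.1. Morphisms and local spaces

If $b\in\hat E$ has support $gG_Ag^{-1}$, let $L_b$ be the image of the Cayley graph of the coset $gG_A$ under $(\pi_v)_{v\in|b|}$, extended linearly on edges. Give it the $\ell^1$ metric. It does not depend on $g$, it equals $\mathbb R$ for stable $b$, and it contains $0$ for $b\in\hat\Gamma$. Each $g\in G$ induces an isometry $L_b\to L_{gb}$, which is the identity if $g\in|b|^\perp$.

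A *morphism* is a colour-preserving isomorphism $\theta$ together with bijections $\theta_b:L_b\to L_{\theta b}$. For stable $b$, we require $\theta_b$ to be affine with slope $s(b)/s(\theta b)$. For markers it is arbitrary. Every colour-preserving isomorphism underlies a morphism, and group elements act as morphisms. Agreement of two morphisms on a set includes agreement of the maps $\theta_b$ there.

By (2.3) and §2.1, we have:

**(5.1)** Let $v\in E$, and let $C\subset\hat E\setminus\mathrm{lk}(\hat v)$ be connected. Either $C=\{b\}$ with $v\in|b|$, or $\pi_v(|b|)$ is defined for all $b\in C$ and has a constant value $\pi_v(C)$.

For a wing $D$ at a cut $\Lambda$, put
$$Y_D=\bigsqcup_\sigma\ \prod_{b\in\sigma}L_b,\qquad Y(\Lambda)=\bigsqcup_DY_D,$$
where $\sigma$ runs over the maximal cliques of $D\cap\Lambda^\perp$. We call the products *sheets*. For thin $D$, the only clique is empty and $Y_D$ is a point.

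A point $x$ in the sheet $(D,\sigma)$ has a coordinate $x_v$ for each vertex $v$ of $P_\Lambda$, defined as follows.

- If $v\in|b|$ for some $b\in\sigma$, read $x_v$ from the factor $L_b$.
- Otherwise, if $\sigma\ne\emptyset$, put $x_v=\pi_v(\sigma\setminus\mathrm{lk}(\hat v))$. This set is nonempty by maximality.
- If $\sigma=\emptyset$, put $x_v=\pi_v(D)$.

Give $Y(\Lambda)$ the pseudometric $\sum_v|x_v-y_v|$.

Suppose $\Lambda$ is standard, $q\in P_\Lambda$, and $D$ meets $q\hat\Gamma$. Every maximal clique $\sigma$ of $D\cap\Lambda^\perp\cap q\hat\Gamma$ is maximal in $D\cap\Lambda^\perp$, as one sees using $b\mapsto\bar b$. Its sheet contains a point with coordinates $\pi_v(q)$. We say that this point lies *over $q$*.

Every point is at bounded distance, within its sheet, from a point over some $q$. Indeed, its clique lies in some $q\hat\Gamma$ with $q\in P_\Lambda$, and the product of the supports acts transitively on the vertices of the sheet. So $Y(\Lambda)$ is quasi-isometric to $P_\Lambda$. For ordinary $D$, the subspace $Y_D$ corresponds to the coset given by Lemma 2.1(c). In particular, $Y(\emptyset)$ is quasi-isometric to $G$.

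A morphism $\theta$ induces a bijection $Y(\Lambda)\to Y(\theta\Lambda)$, sheet by sheet. Call $\theta$ *$K$-good at $\Lambda$* if this bijection is a $K$-quasi-isometry, meaning that it and its inverse satisfy $d(fx,fy)\le Kd(x,y)+K$. Our goal is a morphism that is good at $\emptyset$.

Two morphisms *agree at $\Lambda$* if they agree on $\Lambda^\perp$ and send each wing at $\Lambda$ to the same wing. They then induce the same map on $Y(\Lambda)$.

### 5.2. Gluing

Let $\Lambda_1\not\subset\Lambda$ be cuts. Say that $\Lambda_1$ *lies in* $C$ if $C$ is the only component of $\hat E\setminus\Lambda$ that it meets. If it meets several components, say that it *crosses* $\Lambda$.

**Lemma 5.1.** *(a) Suppose $\Lambda_1$ lies in $C$. At most one wing at $\Lambda_1$ meets $\Lambda$, and such a wing contains every wing $D\ne C$ at $\Lambda$. The other wings at $\Lambda_1$ are contained in $C$. Morphisms agreeing on $C\cup\Lambda$ agree at $\Lambda_1$.*

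*(b) If $\Lambda_1$ crosses $\Lambda$, morphisms agreeing on $\Lambda$ agree at $\Lambda_1$.*

*(c) For each wing $D$ at $\Lambda$, let $\theta^D$ be a morphism agreeing with $\theta$ on $\Lambda$. Suppose $D\mapsto\theta^D(D)$ is a bijection onto the wings at $\theta\Lambda$. Then the map equal to $\theta^D$ on each $D$, and to $\theta$ elsewhere, is a morphism.*

*Proof.* (a) If $\Lambda\neq\emptyset$, there is a wing $D\ne C$. For each such wing, $D\cup(\Lambda\setminus\Lambda_1)$ is connected and avoids $\Lambda_1$. A wing at $\Lambda_1$ that avoids $\Lambda$ has a neighbour in $C$, so it lies in $C$. Finally, $C\cup\Lambda$ contains $\Lambda_1\cup\Lambda_1^\perp$ and meets every wing at $\Lambda_1$.

(b) Here $\Lambda_1^\perp\subset\Lambda$, and every wing at $\Lambda_1$ meets $\Lambda$. By (2.2), the restriction of a morphism to $\Lambda$ determines the image of one such wing. It therefore determines the image of $\Lambda_1$, and then the images of all its wings.

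(c) The map is a graph isomorphism, and it preserves the colours of the wings at $\Lambda$. By (a) and (b), it preserves colours at every cut not contained in $\Lambda$. If $\Lambda_1\subsetneq\Lambda$, then $\Lambda\setminus\Lambda_1$ and all wings at $\Lambda$ lie in one component of $\hat E\setminus\Lambda_1$. So each wing at $\Lambda_1$ contains a vertex where the map equals $\theta$, and has the same image as under $\theta$. ∎

### 5.3. Control on one wing

**Lemma 5.2.** *For every $K$ there is $K'$ with the following property. If $\theta$ is $K$-good at every cut strictly containing $\Lambda$, then $\theta:Y_D\to Y_{\theta D}$ is a $K'$-quasi-isometry for every ordinary wing $D$ at $\Lambda$.*

*Proof.* Assume that $\Lambda$ is standard and $S=D\cap\Lambda^\perp\neq\emptyset$. By symmetry, we only need the upper bound.

If $b\in S$ is a marker, then $\{b\}$ is a wing at the cut $\mathrm{lk}(b)\supsetneq\Lambda$, so $\theta_b$ is a $K$-quasi-isometry. Thus $\theta$ is uniformly coarsely Lipschitz on every sheet. Each edge $(q,qa)$ of the coset of $D$ is realised in a sheet whose clique contains $q\hat a$. So it suffices to bound $d(\theta x,\theta y)$ when $x,y\in Y_D$ lie over the same $q$. Translating, take $q=1$.

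For a vertex $w$ of $P_{\theta\Lambda}$, put $b(w)=\theta^{-1}(\hat w)\in\Lambda^\perp$. For $u\in\hat\Gamma\setminus\mathrm{lk}(b(w))$, define
$$h_u(w)=\begin{cases}\text{the $w$-coordinate of }\theta_u(0)&\text{if }w\in|\theta u|,\\ \pi_w(|\theta u|)&\text{otherwise.}\end{cases}$$
By (5.1), this depends only on the component of $u$ in $\hat E\setminus\mathrm{lk}(b(w))$.

Let $\Lambda_1$ be a standard cut with $b(w)\in\Lambda_1^\perp$, and let $z\in Y(\Lambda_1)$ lie over $1$ in a sheet $(W,\sigma)$. The definition of the coordinates gives
$$(\theta z)_w=h_u(w)\quad\text{if }u\in\sigma\setminus\mathrm{lk}(b(w)),\text{ or if }u\in W\cap\hat\Gamma\text{ and }b(w)\notin W.\tag{5.2}$$
In particular, $(\theta x)_w=(\theta y)_w$ unless $b(w)\in S$.

For $b(w)\in S$, put $c(w)=\overline{b(w)}$. This vertex lies in $S\cap\hat\Gamma$ and is not adjacent to $b(w)$. We compare both $(\theta x)_w$ and $(\theta y)_w$ with $h_{c(w)}(w)$. By (5.2), it suffices to bound, for each $u\in S\cap\hat\Gamma$, the sum
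$$\sum_{w\,:\ b(w)\in S\setminus\mathrm{lk}(u)}|h_u(w)-h_{c(w)}(w)|.\tag{5.3}$$

Consider a nonzero term, and write $b=b(w)$ and $c=c(w)$. The component $C$ of $u$ in $\hat E\setminus\mathrm{lk}(b)$ does not contain $c$. Let $C_*$ be the component of $c$ in $\hat E\setminus\partial C$, and put
$$\Lambda_1=\partial C_*\subset\partial C\subset\mathrm{lk}(b).$$
Then $\Lambda_1$ is a cut, with distinct wings $W\ni u$ and $C_*\ni c$. It is standard by Lemma 2.2. It contains $\Lambda$ because $u,c\in\Lambda^\perp$, and it differs from $\Lambda$ because $u,c\in D$. So $\theta$ is $K$-good at $\Lambda_1$.

By Lemmas 2.1(c) and 2.2, the sets $\Lambda_1^\perp$ and $W\cap\Lambda_1^\perp$ are preserved by $b\mapsto\bar b$. Hence $c\in\Lambda_1^\perp$ and $b\notin W$.

Choose $z,z_*\in Y(\Lambda_1)$ over $1$, with $z\in Y_W$ and with $c$ in the clique of $z_*$. Make these choices depend only on $(u,\Lambda_1,c)$. By (5.2), our term equals $|(\theta z)_w-(\theta z_*)_w|$. Since $d(z,z_*)=0$, the terms with a given pair $(\Lambda_1,c)$ sum to at most $K$. Thus (5.3) is at most $2^{\#\Gamma}\cdot\#\hat\Gamma\cdot K$. ∎

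### 5.4. Straightening at one cut

**Lemma 5.3.** *For every $K$ there is $K'$ with the following property. Let $\theta$ be a morphism, $\Lambda$ a cut and $R$ a wing at $\Lambda$. Let $\Phi\ni\theta$ be a set of morphisms agreeing with $\theta$ on $\Lambda$, closed under postcomposition by $P_{\theta\Lambda}$. Assume that:*

- *each member of $\Phi$ is a $K$-quasi-isometry on $Y_D$, for every ordinary wing $D$ at $\Lambda$;*
- *whenever $D$ and $D_*$ are in the same class, some member of $\Phi$ sends $D$ to $\theta D_*$.*

*Then a morphism that is $K'$-good at $\Lambda$ can be obtained by gluing members $\theta^D\in\Phi$ with $\theta^R=\theta$, and then redefining $\theta_b$ for the markers $b$ of $\Lambda$.*

*Proof.* Assume that $\Lambda$ and $\theta\Lambda$ are standard. Put $P=P_\Lambda$ and $P'=P_{\theta\Lambda}$. Identify the classes at the two cuts through $\theta$. Below, "bounded" and "uniform" refer to constants depending only on $K$.

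*Step 1: ordinary thick wings.* We choose $\theta^D$ for these wings, together with a uniform quasi-isometry $f:P\to P'$ at bounded distance from $\theta^D$ on each $Y_D$.

If $\Lambda$ is not free, it has a single thick wing, and we use $\theta$. If $\Lambda$ is free but has no ordinary thick wing, then $P$ and $P'$ are nonabelian free groups, and we use a fixed quasi-isometry.

In the remaining case, $P=P_1*\dots*P_m*F$ with $m\geq1$ and $F$ free, and either $m\ge2$ or $F\ne1$. The ordinary thick wings correspond to the cosets of the $P_i$, which we call *pieces*. Take the disjoint union of their Cayley graphs. Add *bridges* from $q\in qP_1$ to $q\in qP_i$ for $i\ge2$, and from $q\in qP_1$ to $qt\in qtP_1$ for $t$ in the basis of $F$. The resulting graph is quasi-isometric to $P$, and collapsing its pieces gives a Bass–Serre tree. Do the same for $P'$.

Root the trees at $D_0$ and $\theta D_0$, where $D_0=R$ if $R$ is a piece. Put $\theta^{D_0}=\theta$. Each non-root piece $C$ has an *entry point* $e(C)\in C$, on the bridge to its parent. Every other vertex of a piece carries a bridge to a child. Each non-root piece has strict descendants in every class of pieces, with entry points within distance $4$ of its own.

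Let $\mathcal T(C)$ consist of $C$ and its descendants. A *region with top $C$* is either $\mathcal T(C)$, or $\mathcal T(C)\setminus\mathcal T(C_1)$ for a strict descendant $C_1$. Suppose $C$ is not the root and we are given a list of $k$ classes. A descending chain $C=C_0,C_1,\dots,C_k$ then splits $\mathcal T(C)$ into $k+1$ regions. We can choose $C_1,\dots,C_k$ in the listed classes, with entry points within $4k$ of $e(C)$.

We pair regions recursively, starting with the two whole trees. Suppose regions with tops $D,D'$ are paired, and $\theta^D\in\Phi$ sends $D$ to $D'$. Removing the tops leaves regions whose tops are children of $D$ or $D'$. On each side at most one child is missing, and at most one of these regions is not a full subtree.

Choose a maximal $\rho$-separated set $\mathcal N$ in the piece $D$. Assign each remaining child of $D$ to a nearest $p\in\mathcal N$. Assign each remaining child of $D'$ to some $p\in\mathcal N$ with $\theta^D(p)$ nearest. Pieces are infinite and connected. So, for a large $\rho=\rho(K)$, each $p$ receives at least two children on each side. It receives boundedly many, all at bounded distance.

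For each $p$ and each side, choose an assigned child whose region is a full subtree. Split it using the list of classes of the children assigned to $p$ on the other side. The two sides now have the same list of classes at $p$, so we can pair their regions by class. For each new pair of tops $C,C'$, choose $\theta^C\in\Phi$ sending $C$ to $C'$. After postcomposing with an element of the stabiliser of $C'$ in $P'$, it sends $e(C)$ boundedly close to $e(C')$.

Every piece eventually becomes a top, since it has finitely many ancestors. Let $f$ be the union of the resulting maps on pieces. To show that $f$ is uniformly coarsely Lipschitz, we must control it across the bridge between a piece $C$ and its parent $C^-$.

Let $a(C)$ be the top of the region whose subdivision made $C$ a top. By construction, there is $p_C\in a(C)$ for which both $d(p_C,e(C))$ and $d(fp_C,fe(C))$ are bounded. The parent $C^-$ lies in the region with top $a(C)$, so $a(C)=a^j(C^-)$ for some $j\ge0$. The entry points of $C^-,\dots,a^{j-1}(C^-)$ are distinct points on a geodesic from $e(C)$ to $p_C$. So $j$ is bounded.

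Both ends of the bridge are therefore joined to $p_C$ by boundedly many steps. Each step is either a bounded move inside one piece, or a move from some $e(C_1)$ to $p_{C_1}$. Under $f$, each such step has bounded length. This controls $f$, and the same argument controls its inverse.

*Step 2: thin wings.* A class $\mathfrak c$ of thin wings is a union of $n$ copies of $P$, and $\theta\mathfrak c$ is a union of $n'$ copies of $P'$. Here $n,n'$ are bounded. We need a bijection $\mathfrak c\to\theta\mathfrak c$ at bounded distance from $f$. Recall that a locally finite bipartite graph satisfying Hall's condition on both sides has a perfect matching.

Suppose $P$ is nonabelian. Then so is $P'$, and both are nonamenable. Join $D$ to $D'$ if $d(fD,D')\le\rho$. The map $f$ and a quasi-inverse have bounded fibres. By nonamenability, passing to the $\rho$-neighbourhood of a finite set multiplies its size by a factor that tends to infinity with $\rho$, uniformly in the set. So Hall's conditions hold for a bounded $\rho$. This is Whyte's argument [Wh].

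Suppose $P$ is abelian, with basis $Q$. Then $f$ is a diagonal affine map, and balance gives
$$\det f=\prod_{v\in Q}\frac{s(v)}{s(\theta v)}=\frac n{n'}.$$
Divide each unit cube of $\mathbb R^Q$ into $n$ equal boxes, one for each wing of $\mathfrak c$ over the corresponding lattice point. Do the same in the target with $n'$. The $f$-images of the first boxes and the second boxes form two tilings by bounded tiles of equal volume. The graph recording overlaps of positive volume satisfies Hall's conditions.

If $R$ is thin, postcompose all choices with an element of $P'$, so that the image of $R$ and the wing $\theta R$ lie over the same point. Then exchange two images, so that $R$ goes to $\theta R$. Realise the bijections by members of $\Phi$, using $\theta$ for $R$.

*Step 3: markers.* For a marker $b$ of $\Lambda$, keep the vertex $\theta b$ and replace $\theta_b$ by a bijection at bounded distance from $f$. To construct one, partition $L_b$ and $L_{\theta b}$ into the Voronoi cells of a sparse net and of its image. Corresponding cells are bounded and have the cardinality of the continuum, so they can be matched bijectively.

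The resulting map on $Y(\Lambda)$ is at bounded distance from $f$. ∎

Redefining $\theta_b$ for a marker $b$ of $\Lambda$ affects $Y(\Lambda_1)$ only if $b\in\Lambda_1^\perp$, that is, only if $\Lambda_1\subset\Lambda$.

### 5.5. Straightening at all cuts

The *rank* of a cut $\Lambda$ is the greatest length of a chain of cuts from $\emptyset$ to $\Lambda$. It is preserved by isomorphisms and is at most $\#\Gamma$. We choose constants $K_k$ by descending induction on $k$, and say *good at $\Lambda$* for $K_{\operatorname{rank}\Lambda}$-good. At the same time we prove the following two statements, for morphisms in either direction.

**$(A_k)$** *Let $\theta$ be good at all cuts of rank $>k$. Let $\Lambda$ have rank $k$, and let $R$ be a wing at $\Lambda$. Then a modification as in Lemma 5.3 makes $\theta$ good at $\Lambda$ and keeps it good at all cuts of rank $>k$.*

**$(B_k)$, for $k\ge1$.** *Let $\Lambda_0$ have rank $<k$, and let $\theta$ be good at all cuts of rank $\ge k$ that cross $\Lambda_0$. Then there is a morphism that is good at all cuts of rank $\ge k$, agrees with $\theta$ on $\Lambda_0$, and gives each component of $\hat E\setminus\Lambda_0$ the same image as $\theta$.*

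For large $k$, statement $(B_k)$ is trivial.

**$(B_{k+1})$ implies $(A_k)$.** Let $\Phi$ consist of the morphisms that agree with $\theta$ on $\Lambda$ and are good at all cuts of rank $>k$. It is closed under postcomposition by $P_{\theta\Lambda}$. Lemma 5.2 gives the first hypothesis of Lemma 5.3, with a uniform constant.

For the second hypothesis, let $D,D_*$ be in the same class. By the definition of a class, some morphism agrees with $\theta$ on $\Lambda$ and sends $D$ to $\theta D_*$. By Lemma 5.1(b), it is good at the cuts of rank $>k$ that cross $\Lambda$. Statement $(B_{k+1})$ replaces it by a member of $\Phi$ with the same image of $D$.

Apply Lemma 5.3, and let $K_k$ be the resulting constant. A cut of rank $>k$ is not contained in $\Lambda$. By Lemma 5.1, the new morphism agrees at that cut with some member of $\Phi$, so it is good there.

**$(B_{k+1})$ and $(A_k)$ imply $(B_k)$.** By $(B_{k+1})$ and Lemma 5.1(b), we may assume that $\theta$ is good at all cuts of rank $>k$. Let $\mathcal C$ be the set of cuts of rank $k$ that do not cross $\Lambda_0$. Each lies in one component of $\hat E\setminus\Lambda_0$. We treat them by a back-and-forth argument.

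Say that $\Lambda\in\mathcal C$ *splits* a finite set $F\subset\hat E$ if two wings at $\Lambda$ meet $F\cup\Lambda_0$. By Lemma 5.1(a), no cut in $\mathcal C$ splits $\emptyset$.

Only finitely many cuts split a given $F$. If $\Lambda_0=\emptyset$, this is Lemma 2.2. Otherwise choose $z_1,z_2$ in different wings at $\Lambda_0$. By Lemma 5.1(a), a wing at $\Lambda$ meeting $\Lambda_0$ contains $z_1$ or $z_2$. So Lemma 2.2 applies to $F\cup\{z_1,z_2\}$.

Call a pair $(\varphi,F)$ *admissible* if:

- the morphism $\varphi$ agrees with $\theta$ on $\Lambda_0$ and on the images of the components of $\hat E\setminus\Lambda_0$;
- $\varphi$ is good at all cuts of rank $>k$, and at all cuts in $\mathcal C$ that split $F$.

The pair $(\theta,\emptyset)$ is admissible. We show that any vertex $u$ can be added to $F$ without changing the images of the vertices of $F$.

Let $\Lambda_1,\dots,\Lambda_m$ be the cuts that split $F\cup\{u\}$ but not $F$. Each $\Lambda_j$ has exactly one wing $R_j$ meeting $F\cup\Lambda_0$, and another wing $U_j$ containing $u$. The $U_j$ are distinct, since $\partial U_j=\Lambda_j$. Order them so that $U_i\subset U_j$ implies $i\ge j$. Apply $(A_k)$ successively to $(\Lambda_1,R_1),\dots,(\Lambda_m,R_m)$.

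The $j$-th step changes images of vertices only in wings that avoid $F\cup\Lambda_0$. These wings all lie in one component of $\hat E\setminus\Lambda_0$. The markers of $\Lambda_j$ are not in $\Lambda_0$, since otherwise $\Lambda_j$ would cross $\Lambda_0$. So the first condition of admissibility persists.

It remains to check that the $j$-th step does not disturb a cut $\Lambda\in\mathcal C$ that splits $F$ or equals some $\Lambda_i$ with $i<j$. Such a $\Lambda$ is not contained in $\Lambda_j$, since the two cuts are distinct and have equal rank. By Lemma 5.1, it can be disturbed only if it lies in a wing $D\ne R_j$ at $\Lambda_j$.

In that case, all wings at $\Lambda$ but at most one are contained in $D$, which avoids $F\cup\Lambda_0$. So $\Lambda$ does not split $F$. If $\Lambda=\Lambda_i$, the exceptional wing is $R_i$, so $u\in U_i\subset D$. Then $D=U_j$, contradicting the ordering. Hence the new pair is admissible.

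The same argument applied to $\varphi^{-1}$ adds any prescribed vertex to $\varphi(F)$. Alternate the two operations so as to exhaust both graphs. The image and preimage of each vertex are eventually constant. So is each map $\varphi_b$: once $b\in F$, it changes only if $b$ is a marker and its own cut is treated, which happens at most once.

By (2.2), the image of a wing is determined by the images of finitely many vertices, so it is also eventually constant. The limit is therefore a morphism. Its value at each point of each $Y(\Lambda)$ is the eventual value of the sequence. Every cut in $\mathcal C$ eventually splits $F$, so the limit is good at these cuts and at all cuts of rank $>k$. By Lemma 5.1(b), it remains good at the cuts of rank $k$ that cross $\Lambda_0$. This proves $(B_k)$.

**Conclusion.** Start with any morphism $\hat E\to\hat E'$. No cut crosses $\emptyset$, so $(B_1)$ gives a morphism that is good at every nonempty cut. Then $(A_0)$ makes it good at $\emptyset$. It induces a quasi-isometry between the two spaces $Y(\emptyset)$, and hence between $G$ and $G'$. This proves Theorem D, and with it Theorem A. ∎
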